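\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}

\title[Spin-1 XY chain]
{Asymptotic completeness of the spin-1 XY chain}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that magnon scattering in the spin-1 XY chain on $\mathbb{Z}$ is asymptotically complete for any number of magnons, although its scattering operator does not factorize. Completeness is obtained at the same time for an infinite-dimensional family of boson chains with occupation-dependent hopping.
\end{abstract}

\maketitle

\section{Introduction}
A quantum many-body system is asymptotically complete if each of its states breaks up, at large times, into freely moving constituents. For $n$-body Schr\"odinger operators with short-range potentials this was proved by Sigal and Soffer \cite{SS} (see also \cite{Gr}), after earlier results for weak \cite{IO} and for repulsive \cite{L} potentials. The general proofs rely on the kinetic energy being quadratic. On a lattice the velocity of the center of mass is usually not conserved in a collision, and no comparable theory is available (cf. \cite{De,Ge} for Mourre estimates with nonquadratic kinetic energies).

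The problem arises in particular for magnons in quantum spin systems. Wave operators were constructed for the Heisenberg ferromagnet in \cite{H}, and for general gapped spin systems in \cite{BDN} (see also \cite{Dy}). Completeness in the two-magnon sector of the Heisenberg model is due to Graf and Schenker \cite{GS}. For an arbitrary number of particles, it is known for models solved by the Bethe Ansatz, such as the spin-$\frac12$ Heisenberg chain \cite{BT} and the $q$-boson system \cite{DE,R}. There are also perturbative results for fermions \cite{BM}. As far as we are aware, it has remained open whether completeness holds at all particle numbers in any translation invariant spin chain that is neither exactly solvable nor weakly coupled.

Here we answer this question affirmatively for the spin-1 XY chain
\begin{equation}\label{XY}
H_{XY}=\sum_{l\in\mathbb{Z}}\bigl(S^x_lS^x_{l+1}+S^y_lS^y_{l+1}\bigr),
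\end{equation}
a standard example of a nonintegrable Hamiltonian (cf. e.g. \cite{SI}). The proof applies to a family of boson chains defined by conditions that do not involve the particle number. It uses the positive commutator method of Putnam and Kato \cite{P,K2}, as did Lavine's work on repulsive potentials \cite{L}. The new ingredient is the choice of observable: we weight the current through a bond exponentially in the \emph{number of particles} to its right. (Exponentials of the counting function are familiar from exclusion processes \cite{Ga}.) With this weight, the repulsion between neighbors dominates the terms that violate current conservation. It follows that three particles spend only a finite time in contact. The dynamics can then be compared with that of the $q$-boson system with the same two-body interaction, which is diagonalized by Hall-Littlewood functions. At the end we verify that three magnons of the chain \eqref{XY} scatter diffractively.

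\section{Boson chains with occupation-dependent hopping}
Fix a maximal occupation number $M\in\{2,3,\ldots\}\cup\{\infty\}$. A configuration of $n\geq1$ particles on $\mathbb{Z}$ is a point of
\begin{equation*}
\Lambda_n:=\{\lambda\in\mathbb{Z}^n\mid\lambda_1\geq\lambda_2\geq\cdots\geq\lambda_n\},
\end{equation*}
and $m_l=m_l(\lambda)$ stands for the number of its particles at the site $l$. We put
\begin{equation*}
\Lambda_n^M:=\{\lambda\in\Lambda_n\mid m_l(\lambda)\leq M\text{ for all }l\},\qquad
\mathcal{H}:=\mathbb{C}|0\rangle\oplus\bigoplus_{n\geq1}\ell^2(\Lambda_n^M).
\end{equation*}
Inner products are linear in the second argument, and functions of the configuration are identified with multiplication operators.

Let $g(m)>0$ for $1\leq m\leq M$. We set $g(0):=0$, and $g(M+1):=0$ if $M$ is finite. The annihilation operator $b_l$ removes a particle from the site $l$ with amplitude $g(m_l)^{1/2}$. Operators at different sites commute, and
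\begin{equation}\label{bb}
b_l^*b_l=g(m_l),\qquad b_lb_l^*=g(m_l+1).
\end{equation}
Our Hamiltonian is
\begin{equation}\label{H}
H:=T+T^*,\qquad T:=\sum_{l\in\mathbb{Z}}a_l,\qquad a_l:=b_{l+1}^*b_l .
\end{equation}
Thus a particle hops from a site with $m$ particles to a neighboring site with $m'$ particles with amplitude $(g(m)g(m'+1))^{1/2}$. The chain will be called \emph{admissible} if
\begin{equation}\label{adm}
g(2)\leq g(1)=1\quad\text{and}\quad |g(m)-1|\leq\epsilon:=10^{-3}\quad(1\leq m\leq M).
\end{equation}
In this case $H$ is bounded and self-adjoint on each $\ell^2(\Lambda_n^M)$.

Two examples matter most. For $M=2$ and $g(1)=g(2)=1$ we have $m_l=S_l^z+1$ and $b_l=S_l^-/\sqrt2$ in terms of spin-1 operators. Then $H=H_{XY}$, the vacuum $|0\rangle$ is the fully polarized state, and the particles are magnons. For $M=\infty$ and
\begin{equation}\label{qg}
g(m)=[m]:=\frac{1-q^m}{1-q}\qquad(-1<q<1)
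\end{equation}
one obtains the $q$-boson Hamiltonian \cite{BIK}, which we denote by $H_q$. It is admissible for $-\epsilon\leq q\leq0$, because $[m]-1=q[m-1]$ and $0\leq[m-1]\leq1$.

The free dynamics is generated by the operator
\begin{equation*}
(\Delta f)(\mu):=\sum_{j=1}^n\bigl(f(\mu+e_j)+f(\mu-e_j)\bigr)
\end{equation*}
on $\ell^2(\mathbb{Z}^n)$, where $e_1,\ldots,e_n$ are the unit vectors. If we write
\begin{equation*}
f(\mu)=(2\pi)^{-n}\int_{\mathbb{T}^n}\hat f(\xi)e^{i\mu\cdot\xi}\,\mathrm{d}\xi,\qquad\mathbb{T}:=\mathbb{R}/2\pi\mathbb{Z},
\end{equation*}
then $\Delta$ multiplies $\hat f$ by $E(\xi):=2\sum_j\cos\xi_j$. Free bosons are described by the subspace $\ell^2_s(\mathbb{Z}^n)$ of symmetric functions. We map it to $\ell^2(\Lambda_n^M)$ by
\begin{equation}\label{I}
(If)(\lambda):=\begin{cases}\sqrt{n!}\,f(\lambda)&\text{if }\lambda_1>\lambda_2>\cdots>\lambda_n,\\0&\text{otherwise.}\end{cases}
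\end{equation}
On configurations without multiply occupied sites, $If$ agrees with the usual $n$-magnon state $(n!)^{-1/2}\sum_\mu f(\mu)b_{\mu_1}^*\cdots b_{\mu_n}^*|0\rangle$. By Eq. \eqref{cone} below, both choices give the same wave operators.

\section{Asymptotic completeness}
The main result reads as follows.

\begin{theorem}[Asymptotic completeness]\label{ac:thm}
For every admissible chain and every $n\geq1$, the wave operators
\begin{equation}\label{W}
W_\pm:=\slim_{t\to\pm\infty}e^{itH}Ie^{-it\Delta}
\end{equation}
exist and are unitary from $\ell^2_s(\mathbb{Z}^n)$ onto $\ell^2(\Lambda_n^M)$.
\end{theorem}

Since $W_\pm$ intertwine the time evolutions and commute with the lattice translations, summation over $n$ gives a description of the whole polarized sector of the spin chain.

\begin{corollary}[Spin-1 XY chain]\label{xy:cor}
The Hamiltonian $H_{XY}$ and the translations on $\mathcal{H}$ are jointly unitarily equivalent to those of free bosons with dispersion $2\cos\xi$. Every vector of $\mathcal{H}$ is both an incoming and an outgoing scattering state of single magnons. In particular, there are no channels containing bound states of magnons, and the $n$-magnon spectrum $[-2n,2n]$ is purely absolutely continuous for all $n\geq1$.
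\end{corollary}

A magnetic field term $h\sum_l(S^z_l+1)$ is constant in each sector and does not alter the wave operators. For $h>2$ it makes $|0\rangle$ a ground state with gap $h-2$. Corollary \ref{xy:cor} then asserts completeness in the entire ground state representation of a gapped chain.

Theorem \ref{ac:thm} rests on a bound for the time spent in triple collisions. Let us call the site $l$ \emph{crowded} if
\begin{equation}\label{crowded}
m_l\geq3,\qquad\text{or}\qquad m_l=2\ \text{ and }\ m_{l-1}+m_{l+1}\geq1 .
\end{equation}
We write $\chi_l$ for the indicator of this event, and $\chi$ for the indicator of the event that some site is crowded. We also introduce the weights
\begin{equation}\label{w}
w_l:=\eta^{\sum_{k>l}m_k},\qquad\eta:=\tfrac18 .
\end{equation}

\begin{theorem}[Triple collisions]\label{coll:thm}
For every admissible chain, every $n\geq1$ and every $\psi\in\ell^2(\Lambda_n^M)$, the vector $\psi_t:=e^{-itH}\psi$ satisfies
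\begin{subequations}
\begin{equation}\label{coll}
\int_{-\infty}^\infty\sum_{l\in\mathbb{Z}}\langle\psi_t,w_l\chi_l\psi_t\rangle\,\mathrm{d}t\leq125\,\|\psi\|^2 .
\end{equation}
In particular,
\begin{equation}\label{smooth}
\int_{-\infty}^\infty\|\chi\psi_t\|^2\,\mathrm{d}t\leq125\cdot8^n\,\|\psi\|^2 .
\end{equation}
\end{subequations}
\end{theorem}

Theorem \ref{coll:thm} is proved in the next section. Theorem \ref{ac:thm} is deduced from it in Sections \ref{q:sec} and \ref{sc:sec}.

\begin{remark}
The condition $g(2)\leq g(1)$ is essential to our commutator estimate. It fails for the XY chain of spin $S\geq\frac32$, where $g(2)/g(1)=2-1/S$. We make no claim about those chains, or about models with bound states such as the Bose-Hubbard chain.
\end{remark}

\section{Proof of Theorem \ref{coll:thm}}
Consider the weighted hopping operators
\begin{equation}\label{B}
T_w:=\sum_{l\in\mathbb{Z}}a_lw_l,\qquad B:=T_w-T_w^* .
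\end{equation}
The nonzero entries in a given row or column of the matrix of $T_w$ carry distinct nonnegative powers of $\eta$, and the hopping amplitudes are at most $1+\epsilon$. Schur's test therefore gives $\|T_w\|\leq(1+\epsilon)/(1-\eta)$, so $\|B\|\leq\frac52$. We will show in three steps that
\begin{equation}\label{pos}
[H,B]\geq\frac1{25}\sum_{l\in\mathbb{Z}}w_l\chi_l .
\end{equation}
This suffices. Indeed, $\frac{\mathrm{d}}{\mathrm{d}t}\langle\psi_t,B\psi_t\rangle=i\langle\psi_t,[H,B]\psi_t\rangle$, so the integral of $\langle\psi_t,[H,B]\psi_t\rangle$ over any bounded interval is at most $2\|B\|\|\psi\|^2\leq5\|\psi\|^2$. This yields Eq. \eqref{coll}, and Eq. \eqref{smooth} follows because $w_l\geq8^{-n}$.

All sums below have finitely many nonzero terms when applied to a given configuration. We abbreviate
\begin{equation*}
\gamma(m):=1-g(m+1),\qquad\delta(m):=g(m)-g(m+1),\qquad G(m):=g(m)g(m-1).
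\end{equation*}

\subsection{}\label{s1}
We first compute the commutator. The hop $a_l$ changes only the weight $w_l$. More precisely,
\begin{equation}\label{rel}
w_la_l=\eta\,a_lw_l,\qquad[w_k,a_l]=0\quad(k\neq l),\qquad w_{l-1}=\eta^{m_l}w_l .
\end{equation}
Moreover, $[a_k^*,a_l]=0$ for all $k\neq l$: at a common site, the two hops either both create or both annihilate a particle. Together with Eq. \eqref{bb} this gives
\begin{align*}
[T^*,T_w]&=\sum_l\bigl(a_l^*a_l-\eta^{-1}a_la_l^*\bigr)w_l\\
&=\sum_l\bigl(g(m_l)g(m_{l+1}+1)-\eta^{-1}g(m_l+1)g(m_{l+1})\bigr)w_l .
\end{align*}
After substituting $g(m+1)=1-\gamma(m)$ and shifting the summation index by means of the last relation in Eq. \eqref{rel}, we obtain
\begin{subequations}
\begin{equation}\label{c1}
[T^*,T_w]=\sum_l\Bigl(g(m_l)(1-\eta^{m_l-1})
+\gamma(m_l)\bigl(\eta^{-1}g(m_{l+1})-\eta^{m_l}g(m_{l-1})\bigr)\Bigr)w_l .
\end{equation}
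Next, we have $[a_l,a_lw_l]=(1-\eta)a_l^2w_l$ and $[a_{l-1},a_l]=\delta(m_l)b_{l+1}^*b_{l-1}$, while $[a_k,a_l]=0$ for $|k-l|>1$. The pair of bonds meeting at $l$ thus contributes $[a_{l-1},a_l](w_l-w_{l-1})$ to $[T,T_w]$, and
\begin{equation}\label{c2}
[T,T_w]=(1-\eta)\sum_la_l^2w_l+\sum_l\delta(m_l)(1-\eta^{m_l})\,b_{l+1}^*b_{l-1}w_l .
\end{equation}
The full commutator is
\begin{equation}\label{c3}
[H,B]=2[T^*,T_w]+[T,T_w]+[T,T_w]^* .
\end{equation}
\end{subequations}
The terms with $m_l=0$ vanish in Eqs. \eqref{c1} and \eqref{c2}, since $g(0)=\gamma(0)=0$.

\subsection{}\label{s2}
We now bound the off-diagonal part of $\langle\psi,[H,B]\psi\rangle$ by diagonal terms, using
\begin{equation}\label{cs}
2|\alpha\beta|\leq c\,|\alpha|^2+c^{-1}|\beta|^2\qquad(c>0).
\end{equation}

The first sum in Eq. \eqref{c2} moves a pair of particles. It links a configuration $\lambda$ with $(m_l,m_{l+1})=(i+2,j)$ to the configuration $\lambda'$ with $(m_l,m_{l+1})=(i,j+2)$, where $0\leq i,j\leq M-2$. The matrix element is
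\begin{equation*}
(1-\eta)\,w_l(\lambda)\sqrt{G(i+2)G(j+2)},\qquad\text{with}\quad w_l(\lambda)=\eta^jw_{l+1}(\lambda').
\end{equation*}
We apply Eq. \eqref{cs} with $\alpha=\sqrt{G(i+2)}\,\psi(\lambda)$, $\beta=\sqrt{G(j+2)}\,\psi(\lambda')$ and
\begin{equation*}
c=\theta(i,j):=\begin{cases}5/6&\text{if }i=0<j,\\6/5&\text{if }j=0<i,\\1&\text{otherwise,}\end{cases}
\end{equation*}
so that $c^{-1}=\theta(j,i)$. The two resulting terms are assigned to the site $l$ of $\lambda$ and to the site $l+1$ of $\lambda'$, respectively.

The second sum in Eq. \eqref{c2} transfers a particle across an occupied site. It links $\lambda$ with $(m_{l-1},m_l,m_{l+1})=(x,m,y)$ to $\lambda'$ with occupation numbers $(x-1,m,y+1)$. The matrix element is
\begin{equation*}
\delta(m)(1-\eta^m)\,w_l(\lambda)\sqrt{g(x)g(y+1)},\qquad\text{with}\quad w_l(\lambda)=\eta^{-1}w_l(\lambda').
\end{equation*}
Here we take $\alpha=\sqrt{g(x)}\,\psi(\lambda)$, $\beta=\sqrt{g(y+1)}\,\psi(\lambda')$ and $c=\kappa_m$, where $\kappa_1:=1$ and $\kappa_m:=2/3$ for $m\geq2$. Both terms are assigned to the site $l$. We subtract them even when the transfer is forbidden by the maximal occupation number, which only lowers the bound.

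Altogether, this shows that
\begin{subequations}
\begin{equation}\label{diag}
[H,B]\geq\sum_{l:\,m_l\geq1}w_l\,d(m_{l-1},m_l,m_{l+1}),
\end{equation}
where
\begin{equation}\label{d}
\begin{split}
d(x,m,y):={}&2g(m)(1-\eta^{m-1})\\
&-(1-\eta)G(m)\bigl(\theta(m-2,y)\mathbf{1}_{y\leq M-2}+\eta^{m-2}\theta(m-2,x)\mathbf{1}_{x\leq M-2}\bigr)\\
&+2\gamma(m)\bigl(\eta^{-1}g(y)-\eta^mg(x)\bigr)\\
&-|\delta(m)|(1-\eta^m)\bigl(\kappa_mg(x)+\kappa_m^{-1}\eta^{-1}g(y)\bigr).
\end{split}
\end{equation}
\end{subequations}
The second line is absent when $m=1$.

\subsection{}\label{s3}
It remains to estimate $d$. There are three kinds of occupied sites.

\smallskip
\emph{Isolated pairs.} Since $G(2)=g(2)$ and $g(0)=0$, we have $d(0,2,0)=0$.

\smallskip
\emph{Crowded sites.} Suppose first that $g(m)=1$ for $1\leq m\leq M$, and write $d_0=u+v$ for the corresponding value of $d$. Here $u$ is the sum of the first two lines of Eq. \eqref{d} and $v$ is the sum of the last two. For $m\geq3$,
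\begin{equation*}
u\geq2(1-\eta^2)-\tfrac65(1-\eta)(1+\eta)=\tfrac{63}{80}.
\end{equation*}
For $m=2$,
\begin{equation*}
u=\tfrac78\bigl(1-\theta(0,y)\mathbf{1}_{y\leq M-2}\bigr)+\tfrac78\bigl(1-\theta(0,x)\mathbf{1}_{x\leq M-2}\bigr).
\end{equation*}
As $x+y\geq1$, this is at least $\frac7{48}$, and it is at least $\frac78$ if $M=2$. If $m<M$, then $\gamma(m)=\delta(m)=0$ and so $v=0$. If $m=M$, then $\gamma(m)=\delta(m)=1$ and
\begin{equation*}
v=\eta^{-1}\bigl(2-\tfrac32(1-\eta^m)\bigr)\mathbf{1}_{y\geq1}-\bigl(\tfrac23+\tfrac43\eta^m\bigr)\mathbf{1}_{x\geq1}\geq-\tfrac{11}{16}.
\end{equation*}
In all cases, therefore,
\begin{equation*}
d_0\geq\min\bigl(\tfrac7{48},\ \tfrac78-\tfrac{11}{16},\ \tfrac{63}{80}-\tfrac{11}{16}\bigr)=\tfrac1{10}.
\end{equation*}
On passing to a general admissible $g$ with the same $M$, the four lines of Eq. \eqref{d} change by at most
\begin{equation*}
2\epsilon,\qquad\tfrac74(2\epsilon+\epsilon^2),\qquad2\bigl(8+\tfrac1{64}\bigr)\epsilon(1+\epsilon),\qquad2\bigl(\tfrac23+12\bigr)\epsilon(1+\epsilon),
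\end{equation*}
respectively. These add up to less than $50\epsilon$. Hence $d\geq\frac1{20}$ at every crowded site.

\smallskip
\emph{Singly occupied sites.} By Eq. \eqref{adm}, the number $\gamma(1)=\delta(1)=1-g(2)$ lies in $[0,\epsilon]$. So Eq. \eqref{d} reduces to
\begin{equation}\label{single}
d(x,1,y)=\delta(1)(1+\eta)\bigl(\eta^{-1}g(y)-g(x)\bigr).
\end{equation}
Let $m_l=1$, so that $w_l=\eta^{-1}w_{l-1}$. The negative term contributed by this site to Eq. \eqref{diag} is $-\delta(1)(1+\eta)g(m_{l-1})w_l$. It vanishes if $m_{l-1}=0$. If $m_{l-1}=1$, it cancels against the positive term $\delta(1)(1+\eta)\eta^{-1}w_{l-1}$ of the site $l-1$. If $m_{l-1}\geq2$, the site $l-1$ is crowded, and the negative term has modulus at most $9\epsilon(1+\epsilon)w_{l-1}\leq\frac1{100}w_{l-1}$.

\smallskip
Every crowded site $l$ thus retains at least $(\frac1{20}-\frac1{100})w_l=\frac1{25}w_l$, and all other remaining terms are nonnegative. This proves Eq. \eqref{pos}. \qed

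\section{The $q$-boson comparison system}\label{q:sec}
For $\sigma\in S_n$ write $\xi_\sigma:=(\xi_{\sigma(1)},\ldots,\xi_{\sigma(n)})$. The normalized Hall-Littlewood functions \cite[Ch.~III]{M} are
\begin{equation}\label{HL}
\Phi_\xi(\lambda):=N(\lambda)^{-1/2}\sum_{\sigma\in S_n}C(\xi_\sigma)e^{i\lambda\cdot\xi_\sigma},\qquad
C(\xi):=\prod_{j<k}\frac{1-qe^{i(\xi_k-\xi_j)}}{1-e^{i(\xi_k-\xi_j)}},
\end{equation}
where $\lambda\in\Lambda_n$ and $N(\lambda):=\prod_l\prod_{m=1}^{m_l(\lambda)}[m]$. Both $\Phi_\xi$ and $|C(\xi)|$ are symmetric in $\xi$. We use the following two facts from \cite[Secs.~5--7]{DE}.
\begin{itemize}
\item[(i)] The difference equation $H_q\Phi_\xi=E(\xi)\Phi_\xi$ holds on $\Lambda_n$.
\item[(ii)] Let $D\subset\mathbb{T}^n$ be a fundamental domain for $S_n$, up to a null set. Then
\begin{equation*}
F\mapsto(2\pi)^{-n}\int_DF(\xi)\,|C(\xi)|^{-1}\Phi_\xi\,\mathrm{d}\xi
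\end{equation*}
is unitary from $L^2(D,(2\pi)^{-n}\mathrm{d}\xi)$ onto $\ell^2(\Lambda_n)$.
\end{itemize}
These are stated in \cite{DE} for $0<q<1$, and they extend to $-1<q<1$. Indeed, the difference equation and the orthogonality relations underlying (ii) are real-analytic in $q$ on this interval. By triangularity, the functions $\xi\mapsto\Phi_\xi(\lambda)$ also continue to span the symmetric trigonometric polynomials.

The next proposition is a variant of the scattering results in \cite{R} and \cite[Sec.~7]{DE}, with free bosons as the reference system. We include the short stationary phase argument.

\begin{proposition}[$q$-Boson wave operators]\label{q:prp}
For $-1<q<1$, the limits
\begin{equation}\label{Ulim}
U_\pm=\slim_{t\to\pm\infty}e^{itH_q}Ie^{-it\Delta}
\end{equation}
exist and are unitary from $\ell^2_s(\mathbb{Z}^n)$ onto $\ell^2(\Lambda_n)$. They are given by
\begin{equation}\label{U}
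U_\pm f=\frac{\sqrt{n!}}{(2\pi)^n}\int_{D_\pm}\hat f(\xi)\,C(\xi)^{-1}\Phi_\xi\,\mathrm{d}\xi ,
\end{equation}
where $D_\pm:=\{\xi\in\mathbb{T}^n\mid\pm\partial_1E(\xi)>\cdots>\pm\partial_nE(\xi)\}$.
\end{proposition}

\begin{proof}
Let $\Gamma\subset\mathbb{R}^n$ be a closed cone and let $f\in\ell^2(\mathbb{Z}^n)$. Then
\begin{equation}\label{cone}
\lim_{t\to\pm\infty}\|\mathbf{1}_\Gamma e^{-it\Delta}f\|=0\quad\text{if }\hat f=0\text{ a.e. on }\{\xi\mid\pm\nabla E(\xi)\in\Gamma\}.
\end{equation}
For smooth $\hat f$ with compact support in the open complement of this set, Eq. \eqref{cone} follows from the nonstationary phase estimate \cite[Thm.~XI.14]{RS}. The general case follows by density. In particular, Eq. \eqref{cone} holds for all $f$ when $\Gamma$ is a hyperplane $\mu_j=\mu_k$, since $\sin\xi_j=\sin\xi_k$ only on a null set.

Define $U_\pm$ by Eq. \eqref{U}. The sets $D_\pm$ are fundamental domains up to null sets. By (i) and (ii), the operators $U_\pm$ are therefore unitary and satisfy $H_qU_\pm=U_\pm\Delta$. For $f\in\ell^2_s(\mathbb{Z}^n)$, define $f^\pm$ by
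\begin{equation*}
\widehat{f^\pm}(\xi_\sigma):=\hat f(\xi)\,C(\xi_\sigma)/C(\xi)\qquad(\xi\in D_\pm,\ \sigma\in S_n).
\end{equation*}
Then $|\widehat{f^\pm}|=|\hat f|$, so $f^\pm\in\ell^2(\mathbb{Z}^n)$. Unfolding the sum in Eq. \eqref{HL} gives
\begin{equation*}
(e^{-itH_q}U_\pm f)(\lambda)=\sqrt{n!}\,N(\lambda)^{-1/2}(e^{-it\Delta}f^\pm)(\lambda)\qquad(\lambda\in\Lambda_n).
\end{equation*}
The Fourier transform of $f^\pm-f$ vanishes on $D_\pm$. By Eq. \eqref{cone} for the cone $\mu_1\geq\cdots\geq\mu_n$, we may thus replace $f^\pm$ by $f$ on the right, with an error that tends to zero in norm as $t\to\pm\infty$. The factor $N(\lambda)^{-1/2}$ is bounded, and it equals $1$ off the hyperplanes $\lambda_j=\lambda_k$. Applying Eq. \eqref{cone} to these hyperplanes, we conclude that $\|e^{-itH_q}U_\pm f-Ie^{-it\Delta}f\|\to0$. This is Eq. \eqref{Ulim}.
\end{proof}

\section{Wave operators}\label{sc:sec}
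Given an admissible chain, we choose
\begin{equation*}
q:=g(2)-1\in[-\epsilon,0],
\end{equation*}
so that $g(m)=[m]$ for $m\leq2$. Let $J:\ell^2(\Lambda_n^M)\to\ell^2(\Lambda_n)$ be the extension by zero. Theorem \ref{coll:thm} applies to both $H$ and $H_q$, which allows us to use Kato's argument for smooth perturbations \cite{K1}.

\begin{proposition}[Comparison with $q$-bosons]\label{comp:prp}
The limits
\begin{equation}\label{Om}
\Omega_\pm:=\slim_{t\to\pm\infty}e^{itH}J^*e^{-itH_q}
\end{equation}
exist and are unitary from $\ell^2(\Lambda_n)$ onto $\ell^2(\Lambda_n^M)$.
\end{proposition}

\begin{proof}
Put $V:=H_qJ-JH$, and consider a hop from a site with $m\geq1$ particles to a neighboring site with $m'$ particles. Its matrix element in $V$ is
\begin{equation*}
\sqrt{[m][m'+1]}-\sqrt{g(m)g(m'+1)},
\end{equation*}
which vanishes unless $m\geq3$ or $m'\geq2$. In either of these cases the two sites hold at least three particles together. One of them is then crowded before the hop, and one of them is crowded after it. Hence $V=\chi V\chi$.

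Let $Z(t):=e^{itH_q}Je^{-itH}$, so that $Z'(t)=ie^{itH_q}Ve^{-itH}$. For $\varphi\in\ell^2(\Lambda_n)$, $\psi\in\ell^2(\Lambda_n^M)$ and $s<t$, the Cauchy-Schwarz inequality gives
\begin{equation*}
|\langle\varphi,(Z(t)-Z(s))\psi\rangle|^2\leq\|V\|^2\int_s^t\|\chi e^{-i\tau H_q}\varphi\|^2\mathrm{d}\tau\int_s^t\|\chi e^{-i\tau H}\psi\|^2\mathrm{d}\tau .
\end{equation*}
By Eq. \eqref{smooth}, the first integral is bounded uniformly for $\|\varphi\|\leq1$, and the second tends to zero as $s,t\to\pm\infty$. So $Z(t)$ converges strongly. Interchanging the roles of $\varphi$ and $\psi$ shows that $Z(t)^*$ converges strongly as well. The limits of $Z(t)^*$ are $\Omega_\pm$, and those of $Z(t)$ are $\Omega_\pm^*$.

From $J^*J=1$ we get $\Omega_\pm\Omega_\pm^*=1$. In the other order,
\begin{equation*}
\|\varphi-Z(t)Z(t)^*\varphi\|=\|(1-JJ^*)e^{-itH_q}\varphi\|\leq\|\chi e^{-itH_q}\varphi\| ,
\end{equation*}
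since a configuration outside $\Lambda_n^M$ has a site with at least three particles. The square of the right-hand side is integrable in $t$ and has a bounded derivative, so it tends to zero. Hence $\Omega_\pm^*\Omega_\pm=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ac:thm}]
The functions $If$ \eqref{I} are supported in $\Lambda_n^M$, whence
\begin{equation*}
e^{itH}Ie^{-it\Delta}=\bigl(e^{itH}J^*e^{-itH_q}\bigr)\bigl(e^{itH_q}Ie^{-it\Delta}\bigr).
\end{equation*}
Both factors are contractions, and by Propositions \ref{q:prp} and \ref{comp:prp} they converge strongly to unitary operators. Therefore $W_\pm=\Omega_\pm U_\pm$ exist and are unitary.
\end{proof}

\section{Three-magnon diffraction}
By Theorem \ref{ac:thm}, the scattering operator
\begin{equation}\label{S}
\mathcal{S}:=W_+^*W_-=U_+^*(\Omega_+^*\Omega_-)U_-
\end{equation}
is unitary on $\ell^2_s(\mathbb{Z}^n)$ for every $n$. For the $q$-boson system it is a Fourier multiplier, by Eq. \eqref{U}, so the set of momenta is preserved. The same is true of any scattering operator that factorizes into two-body phases. We conclude by showing that the spin-1 chain is not of this type.

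\begin{proposition}[Diffraction]\label{diff:prp}
For $H=H_{XY}$ and $n=3$, the operator $\mathcal{S}$ is not a Fourier multiplier.
\end{proposition}

\begin{proof}
Here $q=0$. By Eqs. \eqref{U} and \eqref{S}, it suffices to show that $\Omega_+^*\Omega_-$ is not a multiplication operator in the spectral representation (ii) of $H_0$.

Decompose $\ell^2(\Lambda_3)$ according to the total momentum $p=\xi_1+\xi_2+\xi_3$. The fiber $H_0(p)$ is multiplication by $E$ on a two-dimensional torus modulo $S_3$. As $E$ is real-analytic and nonconstant there, $H_0(p)$ is purely absolutely continuous. For almost every energy $\omega$ in its spectrum, the energy shell is a curve carrying a measure without atoms.

The set $\Lambda_3\setminus\Lambda_3^2$ consists of the translates of $(0,0,0)$, and thus contributes a single unit vector $e$ to each fiber. The fiber $H(p)$ is the compression of $H_0(p)$ to $e^\perp$. So $H(p)\oplus0$ is a perturbation of $H_0(p)$ of rank at most two, and the fibers of $J\Omega_\pm$ are the wave operators of this pair. By the Schur complement formula, its perturbation determinant is $-zR(z)$, where
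\begin{equation*}
R(z):=\langle e,(H_0(p)-z)^{-1}e\rangle .
\end{equation*}
Let $s(p,\omega)$ be the scattering matrix of the pair. The Birman-Krein theorem \cite[Ch.~8]{Y} states that, for almost every $\omega$, the operator $s(p,\omega)-1$ is of trace class and
\begin{equation*}
\det s(p,\omega)=\overline{R(\omega+i0)}\,/\,R(\omega+i0).
\end{equation*}
Now $\pi^{-1}\operatorname{Im}R(\omega+i0)$ is the density of the spectral measure of $e$, so it is positive on a set of positive measure. For almost every $\omega$ in that set, $s(p,\omega)-1$ is compact and nonzero. No multiplication operator on a space without atoms has both of these properties.
\end{proof}

\end{document}
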